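\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Lipschitz Changes of Variables under Dini Perturbations]{Lipschitz Changes of Variables between\\ Dini Perturbations of Log-concave Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Caffarelli's dimension-free Lipschitz estimate for optimal transport maps survives Dini continuous perturbations of both potentials, and that no weaker condition on the modulus of continuity suffices. The proof rests on a three-point maximum principle for the Monge-Amp\`ere equation, which also gives a dimension-free H\"older estimate when the perturbations are only bounded. For Lipschitz perturbations of the target and a Gaussian source, we find the best possible constant.
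\end{abstract}

\maketitle

\section{Introduction}
Caffarelli's contraction theorem \cite{c2} bounds the optimal transport between two probability measures in terms of the Hessians of their potentials. Let $\Om\subseteq\R^n$ be open and convex, let $0<\lambda,\Lambda<\infty$, and let $V:\R^n\to\R$ and $W:\Om\to\R$ be such that
\begin{equation}\label{eq:hyp}
\frac{\Lambda}{2}|x|^2-V(x)\quad\text{and}\quad W(y)-\frac{\lambda}{2}|y|^2\quad\text{are convex.}
\end{equation}
If $e^{-V}$ and $e^{-W}\mathbf 1_\Om$ are probability densities, the theorem says that the optimal map $T$ from the first to the second, for the quadratic cost, obeys
\begin{equation}\label{eq:caff}
\|\nabla T\|_{L^\infty(\R^n)}\le\sqrt{\Lambda/\lambda}.
\end{equation}

Because $n$ does not appear in \eqref{eq:caff}, dimension-free inequalities pass from one measure to the other. Take the isoperimetric inequality $\gamma_n^+(A)\ge\mathcal I(\gamma_n(A))$, where $\gamma_n$ is the standard Gaussian measure, $\gamma_n^+$ its Minkowski boundary measure, and $\mathcal I$ its isoperimetric profile. If $\nu=T_\#\gamma_n$ and $T$ is $M$-Lipschitz, then $T^{-1}(A)+B_\ep\subseteq T^{-1}(A+B_{M\ep})$, and so
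\begin{equation}\label{eq:iso}
\nu^+(A)\ge M^{-1}\gamma_n^+(T^{-1}(A))\ge M^{-1}\mathcal I(\nu(A)).
\end{equation}

It is therefore of interest to know for which perturbations $p$ and $q$ a dimension-free bound persists between the probability measures
\begin{equation}\label{eq:munu}
\mu=e^{-V(x)-p(x)}\,dx\qquad\text{and}\qquad\nu=e^{-W(y)-q(y)}\mathbf 1_\Om(y)\,dy.
\end{equation}
Colombo, Figalli, and Jhaveri \cite[Theorem 1.1]{cfj} obtained one when $\Om=\R^n$, $W-V$ is constant, $p=0$, and $q$ is compactly supported and semiconvex. Wider classes were then handled for the heat flow map of Kim and Milman \cite{km}, which is in general not optimal: see \cite{ne,ms,fms,bp,ce}, and \cite{st} for H\"older perturbations. Fathi, Mikulincer, and Shenfeld \cite[Conjecture 1]{fms} conjectured that the optimal map, too, has a dimension-free Lipschitz bound when $q$ is Lipschitz. Gozlan and Sylvestre \cite{gs} proved such a bound at large distances, and Gw\'o\'zd\'z \cite{g2} recently settled the conjecture, allowing both $p$ and $q$ to be Lipschitz. For the map from $\gamma_n$ to $e^{-q}\gamma_n$, with $q$ an $L$-Lipschitz function, the constant in \cite{g2} is $\exp(4L^2+\log L+O(1))$ as $L\to\infty$, against a lower bound of $\exp(L^2/2)$.

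Here we determine exactly which moduli of continuity can be allowed, and we close the gap between these two constants. By a \emph{modulus} we mean a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. A function $q$ \emph{has modulus} $\omega$ if $|q(y)-q(y')|\le\omega(|y-y'|)$ for all $y,y'$. Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $V$ and $W$ satisfy \eqref{eq:hyp}, and let $\mu$ and $\nu$ be probability measures as in \eqref{eq:munu}. Suppose that $p$ and $q$ have moduli $\omega_p$ and $\omega_q$, and that $\omega(s):=\omega_p(s/\sqrt\Lambda)+\omega_q(s/\sqrt\lambda)$ satisfies the Dini condition
\begin{equation}\label{eq:dini}
\int_0^1\frac{\omega(s)}{s}\,ds<\infty.
\end{equation}
Then the optimal transport $T$ from $\mu$ to $\nu$ is Lipschitz. For every $\rho>0$ with $2\omega(\rho)<\rho^2$,
\begin{equation}\label{eq:main}
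\|\nabla T\|_{L^\infty(\R^n)}\le\sqrt{\frac\Lambda\lambda}\,\bigg(1-\frac{2\omega(\rho)}{\rho^2}\bigg)^{-1/2}\exp\bigg(e^{\omega(\rho)/2}\int_0^\rho\frac{\omega(s)}{s}\,ds\bigg).
\end{equation}
\end{theorem}

A modulus grows at most linearly, so every large $\rho$ is admissible. The bound does not involve $n$, and it reduces to \eqref{eq:caff} when $\omega=0$. The perturbations need not be small, bounded, or differentiable at any point; for instance, they may be H\"older continuous with any positive exponent. Interior second derivative estimates for H\"older or Dini densities are classical \cite{c0,jw}, but they are local and their constants depend on the dimension.

Without any continuity of the perturbations, we still obtain a H\"older estimate in which neither the exponent nor the constant depends on $n$. This is a global, dimension-free counterpart of the regularity theorem in \cite{c1}.

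\begin{theorem}\label{thm:bdd}
Let $V$ and $W$ satisfy \eqref{eq:hyp}, and let $\mu$ and $\nu$ be probability measures as in \eqref{eq:munu}, with $p$ and $q$ bounded and measurable. Set $K:=\osc p+\osc q$ and $\alpha:=e^{-K/2}$. Then the optimal transport $T$ from $\mu$ to $\nu$ satisfies
\begin{equation}\label{eq:holder}
|T(x)-T(x')|\le\frac{4(1+\sqrt{8K})}{\sqrt\lambda}\max\{r^\alpha,r\},\qquad r:=\sqrt\Lambda\,|x-x'|,
\end{equation}
for all $x,x'\in\R^n$.
\end{theorem}

For large Lipschitz perturbations, the constant in \eqref{eq:main} is doubly exponential, and hence worse than that of \cite{g2}. When the source is log-concave, as it is in \cite{cfj} and in the Gaussian case above, a different argument improves on both.

\begin{theorem}\label{thm:sharp}
Let $V$ and $W$ satisfy \eqref{eq:hyp}, and let $\mu$ and $\nu$ be probability measures as in \eqref{eq:munu}, where $p=0$ and $q$ is $L$-Lipschitz. Let $T$ be the optimal transport from $\mu$ to $\nu$, and set $\ell:=L/\sqrt\lambda$.
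\begin{enumerate}
\item[(i)] If $V(x)=\Lambda|x|^2/2+\mathrm{const}$, then
\begin{equation}\label{eq:sharp}
\|\nabla T\|_{L^\infty(\R^n)}\le\sqrt{\frac\Lambda\lambda}\int_\R e^{\ell|s|}\,d\gamma_1(s)\le2\sqrt{\frac\Lambda\lambda}\,e^{\ell^2/2}.
\end{equation}
In every dimension, the first inequality is an equality for $\Om=\R^n$, $W(y)=\lambda|y|^2/2+\mathrm{const}$, and $q(y)=-L|y_1|$.
\item[(ii)] If $V$ is convex, then
\begin{equation}\label{eq:cvx}
\|\nabla T\|_{L^\infty(\R^n)}\le\sqrt{\frac\Lambda\lambda}\,\Big(1+2\sqrt\pi\,\ell\,e^{\ell^2}\Big)^{1/2}.
\end{equation}
\end{enumerate}
\end{theorem}

Part (i) gives the optimal constant in the Gaussian case of the conjecture of \cite{fms}. Its equality case shows that the rate $\ell^2/2$ in part (ii) is optimal too, and that \eqref{eq:iso} is sharp with this constant (take $A=\{y_1<0\}$). In the setting of \cite[Theorem 1.1]{cfj}, where $q$ is supported in $B_R$ and $D^2q\ge-\lambda_q\Id$, the bound \eqref{eq:cvx} holds with $L=\lambda_qR$; see Remark~\ref{rmk:cfj}.

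Theorems~\ref{thm:main} and~\ref{thm:bdd} are proved by maximizing a weighted second difference of the transport potential, minus a function of the increment. Second differences were used in this way by Caffarelli \cite{c2} and Kolesnikov \cite{ko}. Weighted ones appear in \cite{gs}, and a joint maximization in the base point and the increment is central to \cite{g1,g2}. The new step is to \emph{vary the weight as well}. This produces a gain in the determinant of the Hessian without differentiating the Monge-Amp\`ere equation, so that the perturbations enter only through their values at three points.

The method behind Theorem~\ref{thm:sharp} is not new. It is the two-point comparison for the inverse map, in the spirit of Andrews and Clutterbuck \cite{ac}, by which Gw\'o\'zd\'z \cite{g1} obtained sharp diameter bounds for compactly supported targets with a semiconvex potential. We extend it to targets whose potential only has a modulus of convexity.

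Finally, \eqref{eq:dini} cannot be relaxed. If $n\ge2$, every modulus that violates it is the modulus of a compactly supported $q$ for which the optimal transport from $\gamma_n$ to $e^{-q}\gamma_n$ is not Lipschitz. The construction is in the Appendix.

\section{Preliminaries}\label{sec:prelim}
We collect the facts about optimal transport that we need, and we reduce all our estimates to a smooth setting. We write $B_R$ for the open ball of radius $R$ about the origin, and $\osc q:=\sup q-\inf q$. The basic existence result is due to Brenier \cite{b} and McCann \cite{mc}.

\begin{theorem}\label{thm:brenier}
Let $\mu$ and $\nu$ be probability measures on $\R^n$, with $\mu$ absolutely continuous. There is a convex function $\phi$ such that $T=\nabla\phi$ pushes $\mu$ forward to $\nu$, and $T$ is unique $\mu$-almost everywhere. If the second moments are finite, $T$ minimizes $\int|x-T(x)|^2\,d\mu$ among all maps pushing $\mu$ to $\nu$.
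\end{theorem}

We call $T$ the optimal transport whether or not the second moments are finite. Pointwise statements refer to its continuous representative.

We say that $(V,W,\Om)$ is a \emph{regular triple} if $\Om$ is a bounded open convex set whose boundary contains no segment, $V\in C^\infty(\R^n)$, $W\in C^\infty(\overline\Om)$, and $e^{-V}$ and $e^{-W}\mathbf 1_\Om$ are probability densities. Caffarelli's regularity theory \cite{c1}, as extended to unbounded domains in \cite[Theorem 1.1]{cf}, gives the following statement, which is elementary for $n=1$.

\begin{theorem}\label{thm:reg}
For a regular triple, the optimal transport $T=\nabla\phi$ from $e^{-V}dx$ to $e^{-W}\mathbf 1_\Om\,dy$ is a $C^\infty$ diffeomorphism of $\R^n$ onto $\Om$.
\end{theorem}

In this case $D^2\phi>0$, the Legendre transform $\psi$ of $\phi$ is smooth in $\Om$, and $\nabla\psi=T^{-1}$. Changing variables, we have
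\begin{align}
\log\det D^2\phi&=W(\nabla\phi)-V\qquad\text{in }\R^n,\label{eq:MA}\\
\log\det D^2\psi&=V(\nabla\psi)-W\qquad\text{in }\Om.\label{eq:MAdual}
\end{align}

\begin{lemma}\label{lem:approx}
Let $\Om$ be open and convex, and let $\mu=e^{-V}dx$ and $\nu=e^{-W}\mathbf 1_\Om\,dy$ be probability measures, with $V\in L^\infty_{\rm loc}(\R^n)$ and $W\in L^\infty_{\rm loc}(\Om)$. There are standard mollifiers $\eta_j$, constants $c_j,c_j'$, and sets $\Om_j$ with $\overline{\Om_j}+\operatorname{supp}\eta_j\subset\Om$, such that the triples
\[
(V*\eta_j+c_j,\ W*\eta_j+c_j',\ \Om_j)
\]
are regular and have the following property. If their optimal transports satisfy $|T_j(x)-T_j(x')|\le m(|x-x'|)$ for all $j,x,x'$, where $m$ is continuous and $m(0)=0$, then so does the optimal transport from $\mu$ to $\nu$.
\end{lemma}

\begin{proof}
The function $|y|^2-\log\min\{1,\dist(y,\partial\Om)\}$ is strictly convex in $\Om$; the logarithm is read as $0$ if $\Om=\R^n$. For large $j$, let $\Om_j$ be the set where this function is less than $j$, and choose $\eta_j$ with sufficiently small supports shrinking to the origin.

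By Jensen's inequality, $\int_{\Om_j}e^{-W*\eta_j}\le1$. Also $W*\eta_j\to W$ almost everywhere. The lemmas of Fatou and Scheff\'e then give $e^{-W*\eta_j}\mathbf 1_{\Om_j}\to e^{-W}\mathbf 1_\Om$ in $L^1$. The same argument applies to $V$. Hence the normalized measures $\mu_j$ and $\nu_j$ converge to $\mu$ and $\nu$ in total variation.

Take a ball $B$ with $\mu_j(B),\nu_j(B)>1/2$ for all large $j$. Then $T_j(B)$ meets $B$, and by the Arzel\`a-Ascoli theorem a subsequence of $T_j$ converges locally uniformly. The limit is the gradient of a convex function, pushes $\mu$ to $\nu$, and satisfies the same bound. It is the optimal transport by Theorem~\ref{thm:brenier}.
\end{proof}

Mollification preserves convexity, condition \eqref{eq:hyp}, moduli, and oscillation bounds, and it changes a quadratic polynomial only by a constant. Moreover, the dilations $x\mapsto\sqrt\Lambda\,x$ and $y\mapsto\sqrt\lambda\,y$ replace $T$ by $\sqrt\lambda\,T(\cdot/\sqrt\Lambda)$. Thus, in proving Theorems~\ref{thm:main} and~\ref{thm:bdd}, we may assume that
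\begin{equation}\label{eq:normal}
\lambda=\Lambda=1\quad\text{and}\quad(V+p,\,W+q,\,\Om)\text{ is a regular triple.}
\end{equation}

\section{A Three-point Maximum Principle}\label{sec:three}
Throughout this section, $(V,W,\Om)$ is an arbitrary regular triple and $T=\nabla\phi$ is its optimal transport. No convexity of $V$ or $W$ is assumed. We first describe $T$ at infinity; for a ball, this is a lemma of Caffarelli (see \cite{c2} and \cite[Lemma 3.1]{cfj}).

\begin{lemma}\label{lem:infty}
If $|x_m|\to\infty$ and $x_m/|x_m|\to e$, then $T(x_m)$ converges to the unique maximum point of $\la\cdot,e\ra$ on $\overline\Om$.
\end{lemma}

\begin{proof}
Let $\bar y$ be a limit point of $T(x_m)$, and fix $x\in\R^n$. Dividing the inequality $\la T(x_m)-T(x),x_m-x\ra\ge0$ by $|x_m|$ and passing to the limit, we get $\la\bar y,e\ra\ge\la T(x),e\ra$. As $T(\R^n)=\Om$, the point $\bar y$ is a maximum point. There is only one, since $\partial\Om$ contains no segment.
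\end{proof}

For a function $F$ and $t\in[0,1]$, define the weighted second difference
\[
\Delta_tF(x,h):=(1-t)F(x)+tF(x+h)-F(x+th).
\]
For $F=|\cdot|^2/2$, it equals $t(1-t)|h|^2/2$. Bounding $\phi(x+th)$ from below by the tangent planes at $x$ and at $x+h$, with weights $1-t$ and $t$, we find
\begin{equation}\label{eq:tangent}
\Delta_t\phi(x,h)\le t(1-t)\la T(x+h)-T(x),h\ra.
\end{equation}
Let $f\in C^1([0,\infty))$ be positive on $(0,\infty)$, with $f(r)/r\to\infty$ as $r\to\infty$. We study the function
\begin{equation}\label{eq:H}
H(x,h,t):=\Delta_t\phi(x,h)-t(1-t)f(|h|),\qquad(x,h,t)\in\R^n\times\R^n\times[0,1].
\end{equation}

\begin{lemma}\label{lem:compact}
For every $\ep>0$, the set $\{H\ge\ep\}$ is compact, and on it $h\ne0$ and $0<t<1$.
\end{lemma}

\begin{proof}
The set is closed, and by \eqref{eq:tangent} its points satisfy
\[
t(1-t)\big[\la T(x+h)-T(x),h\ra-f(|h|)\big]\ge\ep.
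\]
This excludes $h=0$ and $t\in\{0,1\}$. It also bounds $|h|$, because $T$ is bounded and $f$ is superlinear. If $|x_m|\to\infty$ and $h_m$ is bounded, then along a subsequence $x_m$ and $x_m+h_m$ have a common limiting direction, and $T(x_m+h_m)-T(x_m)\to0$ by Lemma~\ref{lem:infty}. So $|x|$ is bounded on the set as well.
\end{proof}

The next proposition is the main tool of the paper. Its first part follows Caffarelli's argument. Its second part is the gain obtained by moving $t$.

\begin{proposition}\label{prop:three}
Let $x\in\R^n$, $h\ne0$, and $0<t<1$, and set
\[
r:=|h|,\qquad k:=T(x+h)-T(x),\qquad\mathcal D:=\Delta_tV(x,h)-\Delta_tW(T(x),k).
\]
\begin{enumerate}
\item[(i)] If $H(\cdot,\cdot,t)$ has a local maximum at $(x,h)$, then $|k|=f'(r)$ and $\mathcal D\ge0$.
\item[(ii)] If $H$ has a local maximum at $(x,h,t)$ and $rf'(r)>f(r)$, then
\begin{equation}\label{eq:gain}
\mathcal D\ge2\log\frac{f(r)}{rf'(r)-f(r)}.
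\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The condition $\nabla_xH=0$ reads
\begin{equation}\label{eq:collinear}
T(x+th)=T(x)+tk.
\end{equation}
Given this, the condition $\nabla_hH=0$ becomes $k=f'(r)h/r$. Since $\la k,h\ra>0$, it follows that
\begin{equation}\label{eq:kh}
|k|=f'(r)\qquad\text{and}\qquad\la k,h\ra=rf'(r).
\end{equation}
Write $A_s:=D^2\phi(x+sh)$ and $S:=(1-t)A_0+tA_1$. The condition $D^2_xH\le0$ says that $A_t\ge S$. By \eqref{eq:MA}, \eqref{eq:collinear}, and the concavity of $\log\det$,
\begin{equation}\label{eq:det}
\mathcal D=\log\det A_t-(1-t)\log\det A_0-t\log\det A_1\ge\log\det\big(S^{-1/2}A_tS^{-1/2}\big).
\end{equation}
All the eigenvalues of $S^{-1/2}A_tS^{-1/2}$ are at least $1$, so $\mathcal D\ge0$.

(ii) For $\xi\in\R$, consider
\[
G(\ep):=H\big(x+\ep\xi h,\ h,\ t+\ep(1-\xi)\big).
\]
Along this line, the two outer points move with velocity $\xi h$, and the inner point is $x+(t+\ep)h$. Since $G$ has a local maximum at $0$,
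\[
0\ge G''(0)=\xi^2\la Sh,h\ra-\la A_th,h\ra+2(1-\xi)\big[\xi\la k,h\ra+(1-\xi)f(r)\big].
\]
By \eqref{eq:kh}, the last bracket vanishes for
\[
\xi:=-\frac{f(r)}{rf'(r)-f(r)}.
\]
With this choice, $\la A_th,h\ra\ge\xi^2\la Sh,h\ra$. Thus one eigenvalue of $S^{-1/2}A_tS^{-1/2}$ is at least $\xi^2$, and the others are at least $1$. Now \eqref{eq:gain} follows from \eqref{eq:det}.
\end{proof}

\begin{remark}
Under \eqref{eq:hyp}, part (i) with $f(r)=Mr^2/2$ and $M>\sqrt{\Lambda/\lambda}$ gives \eqref{eq:caff}. The right-hand side of \eqref{eq:gain} vanishes when $f$ is quadratic, and it is positive where $rf'<2f$. We can therefore pay for a lack of convexity at a given scale by making $f$ slightly subquadratic there. The Dini condition says that these payments are summable over all scales.
\end{remark}

\section{Dini Perturbations: Proof of Theorem~\ref{thm:main}}\label{sec:dini}
Fix a modulus $\omega\not\equiv0$ satisfying \eqref{eq:dini}, and $\rho>0$ with $2\omega(\rho)<\rho^2$. By concavity, $\omega$ is positive on $(0,\infty)$ and $\omega(s)/s$ is nonincreasing. Set
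\[
\delta:=\frac{2\omega(\rho)}{\rho^2},\qquad\beta:=\sqrt{1-\delta},\qquad M:=\frac1\beta\exp\bigg(e^{\omega(\rho)/2}\int_0^\rho\frac{\omega(s)}{s}\,ds\bigg),
\]
and, for $\kappa>0$,
\[
\overline\omega(\kappa):=\omega\Big(\min\Big\{\frac\kappa2,\frac{2\rho^2}{\kappa}\Big\}\Big)\in(0,\omega(\rho)].
\]
The function $\overline\omega$ bounds the part of the perturbation that uniform convexity fails to absorb at scale $\kappa$.

\begin{lemma}\label{lem:loss}
If $0<a\le\kappa/2$, then $\omega(a)-\delta a\kappa/4\le\overline\omega(\kappa)$.
\end{lemma}

\begin{proof}
If $a\le2\rho^2/\kappa$, then $\omega(a)\le\overline\omega(\kappa)$ by monotonicity. Otherwise $a\kappa\ge2\max\{\rho^2,a^2\}$, and
\[
\delta a\kappa/4\ge\omega(\rho)\max\{1,a^2/\rho^2\}\ge\omega(\rho)\max\{1,a/\rho\}\ge\omega(a).\qedhere
\]
\end{proof}

We next build a function $f$ whose gain in \eqref{eq:gain} exceeds $\overline\omega$ at every scale.

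\begin{lemma}\label{lem:barrier}
There is $f\in C^1([0,\infty))$ such that, for every $r>0$,
\begin{equation}\label{eq:f1}
\frac{r^2}{2\beta}\le f(r)\le\frac{Mr^2}{2},\qquad r\le\beta f'(r),\qquad rf'(r)>f(r),
\end{equation}
and
\begin{equation}\label{eq:f2}
2\log\frac{f(r)}{rf'(r)-f(r)}>\overline\omega(f'(r)).
\end{equation}
\end{lemma}

\begin{proof}
We construct the Legendre transform of $f$. Define
\[
E(\kappa):=\frac12e^{\omega(\rho)/2}\,\overline\omega(\kappa),\qquad I(\kappa):=\int_\kappa^\infty\frac{E(s)}{s}\,ds,\qquad g(\kappa):=\frac\beta2\kappa^2e^{-I(\kappa)}.
\]
Splitting the integral at $s=2\rho$ and changing variables in each part, we get
\[
I(0)=e^{\omega(\rho)/2}\int_0^\rho\frac{\omega(s)}{s}\,ds.
\]
Therefore
\begin{equation}\label{eq:g}
\frac{\kappa^2}{2M}\le g(\kappa)\le\frac{\beta\kappa^2}{2}.
\end{equation}

The function $\kappa E(\kappa)$ is nondecreasing. This is clear for $\kappa\le2\rho$, and for $\kappa\ge2\rho$ it holds because $\omega(s)/s$ is nonincreasing. We draw two conclusions. First,
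\[
g'(\kappa)=\beta\Big(\kappa+\frac{\kappa E(\kappa)}{2}\Big)e^{-I(\kappa)}
\]
is an increasing homeomorphism of $[0,\infty)$. Second, $I(\kappa)\ge\kappa E(\kappa)\int_\kappa^\infty s^{-2}\,ds=E(\kappa)$, so that $g'(\kappa)\le\beta\kappa$.

Let $f(r):=\sup_{\kappa\ge0}\{r\kappa-g(\kappa)\}$. Then $f$ is $C^1$ with $f'=(g')^{-1}$, and \eqref{eq:g} gives the two-sided bound on $f$. Given $r>0$, put $\kappa:=f'(r)$. Then $r=g'(\kappa)\le\beta\kappa$, and
\[
rf'(r)-f(r)=g(\kappa)>0,\qquad f(r)=\kappa g'(\kappa)-g(\kappa)=(1+E(\kappa))\,g(\kappa).
\]
This proves \eqref{eq:f1}. Finally, $e^z<1+ze^z$ for $z>0$. Taking $z=\overline\omega(\kappa)/2\le\omega(\rho)/2$, we get $e^{\overline\omega(\kappa)/2}<1+E(\kappa)$, which is \eqref{eq:f2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We assume \eqref{eq:normal}, so that $\omega=\omega_p+\omega_q$. We may also assume that $\omega\not\equiv0$; otherwise we replace $\omega_q$ by $\ep s$ and let $\ep\to0$ at the end. Let $f$ be given by Lemma~\ref{lem:barrier}, and let $H$ be as in \eqref{eq:H}. We claim that $H\le0$.

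If not, by Lemma~\ref{lem:compact}, $H$ attains its maximum at a point $(x,h,t)$ with $h\ne0$ and $0<t<1$. We apply Proposition~\ref{prop:three} to the triple $(V+p,W+q,\Om)$. Write $r:=|h|$, $\kappa:=|k|=f'(r)$, and $\theta:=t(1-t)$. By \eqref{eq:gain} and \eqref{eq:f2},
\begin{equation}\label{eq:lower}
\mathcal D=\Delta_t(V+p)(x,h)-\Delta_t(W+q)(T(x),k)>\overline\omega(\kappa).
\end{equation}

We now bound $\mathcal D$ from above. By \eqref{eq:hyp}, we have $\Delta_tV(x,h)\le\theta r^2/2$ and $\Delta_tW(T(x),k)\ge\theta\kappa^2/2$. By the concavity of $\omega_p$,
\[
|\Delta_tp(x,h)|\le(1-t)\,\omega_p(tr)+t\,\omega_p((1-t)r)\le\omega_p(2\theta r),
\]
and in the same way $|\Delta_tq(T(x),k)|\le\omega_q(2\theta\kappa)$. Since $r\le\beta\kappa\le\kappa$, we obtain
\[
\mathcal D\le\omega(2\theta\kappa)-\frac{\delta\theta\kappa^2}{2}.
\]
Lemma~\ref{lem:loss}, with $a=2\theta\kappa\le\kappa/2$, now gives $\mathcal D\le\overline\omega(\kappa)$. This contradicts \eqref{eq:lower} and proves the claim.

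By the claim and \eqref{eq:f1}, $\Delta_t\phi(x,h)\le Mt(1-t)|h|^2/2$ for all $(x,h,t)$. In other words, $M|x|^2/2-\phi$ is convex. Hence $0\le D^2\phi\le M\Id$, which is \eqref{eq:main}.
\end{proof}

\begin{remark}\label{rmk:linear}
Let $T$ be the optimal transport from $\gamma_n$ to a probability measure $e^{-q}\gamma_n$. It is shown in \cite[Appendix]{cfj} that the linear estimate $\|\nabla T-\Id\|_{L^\infty}\le C\|q\|_{L^\infty}$ fails for $n\ge2$. It becomes true, uniformly in $n$, with the Dini norm in place of the supremum norm. Indeed, suppose that $q$ has modulus $\omega$ and $\ep:=\int_0^1\omega(s)s^{-1}\,ds\le1/4$. Then $\omega(1)\le\ep$, and \eqref{eq:main} with $\rho=1$, applied to $T$ and to $T^{-1}$, gives
\[
e^{-3\ep}\Id\le\nabla T\le e^{3\ep}\Id\qquad\text{a.e. in }\R^n.
\]
\end{remark}

\section{Bounded Perturbations: Proof of Theorem~\ref{thm:bdd}}\label{sec:bdd}
We use Proposition~\ref{prop:three} twice. Part (i) gives an estimate at large scales, of the kind found in \cite{ko,gs}. Part (ii) carries it down to small scales.

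\begin{proof}[Proof of Theorem~\ref{thm:bdd}]
We assume \eqref{eq:normal}. Since $|\Delta_tp|\le\osc p$ and $|\Delta_tq|\le\osc q$, the quantity $\mathcal D$ associated with $(V+p,W+q,\Om)$ always satisfies
\begin{equation}\label{eq:Dbdd}
\mathcal D\le K-\frac{t(1-t)}{2}\big(|k|^2-r^2\big).
\end{equation}
Fix $c>\sqrt{8K}$, and write $\mathcal B(x,h):=\phi(x+h)-\phi(x)-\la T(x),h\ra\ge0$.

First take $f(r)=r^2/2+cr$ in \eqref{eq:H}. If $H(\cdot,\cdot,1/2)$ were positive somewhere, it would attain its maximum, by Lemma~\ref{lem:compact}. At that point, Proposition~\ref{prop:three}(i) and \eqref{eq:Dbdd} would give $|k|=r+c$ and $0\le\mathcal D\le K-c^2/8<0$. So $H(\cdot,\cdot,1/2)\le0$, and
\[
\mathcal B(x,h)\le\mathcal B(x,h)+\mathcal B(x,-h)=2\Delta_{1/2}\phi(x-h,2h)\le|h|^2+c|h|.
\]
Since $\la T(x+h)-T(x),h\ra=\mathcal B(x,h)+\mathcal B(x+h,-h)$, we deduce from \eqref{eq:tangent} that
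\begin{equation}\label{eq:large}
\Delta_t\phi(x,h)\le Ct(1-t)|h|^2\qquad\text{whenever }|h|\ge1,\qquad C:=2(1+c).
\end{equation}

Now take $f(r)=Cr^{1+\alpha}$ in \eqref{eq:H}. By \eqref{eq:large}, $H\le0$ where $|h|=1$. Suppose that $H$ is positive somewhere in $\{|h|\le1\}$. Then Lemma~\ref{lem:compact} provides a local maximum with $0<r<1$ and $0<t<1$. There $|k|=C(1+\alpha)r^\alpha>r$, so $\mathcal D<K$ by \eqref{eq:Dbdd}. But \eqref{eq:gain} gives $\mathcal D\ge2\log(1/\alpha)=K$, a contradiction.

Together with \eqref{eq:large}, this shows that $\Delta_t\phi(x,h)\le Ct(1-t)\max\{|h|^{1+\alpha},|h|^2\}$ for all $(x,h,t)$. Dividing by $t$ and letting $t\to0$, we get $\mathcal B(x,h)\le C\max\{|h|^{1+\alpha},|h|^2\}$. Hence, if $|v|=|h|=r$,
\[
\la T(x+h)-T(x),v\ra=\mathcal B(x,v)+\mathcal B(x+h,-h)-\mathcal B(x+h,v-h)\le2C\max\{r^{1+\alpha},r^2\}.
\]
Maximizing over $v$ and letting $c\downarrow\sqrt{8K}$, we obtain \eqref{eq:holder}.
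\end{proof}

\section{Lipschitz Perturbations: Proof of Theorem~\ref{thm:sharp}}\label{sec:sharp}
We shall compare $T$ with a one-dimensional model. Let $w\in C^1([0,\infty))$ be such that
\begin{equation}\label{eq:w}
w(0)=0,\qquad w'(0)\le0,\qquad w'\text{ is convex},\qquad\int_0^\infty e^{-w(s)}\,ds<\infty.
\end{equation}
The assumption on the target is that $w'$ is a modulus of convexity for its potential, in the sense of \cite{ac}:
\begin{equation}\label{eq:profile}
\Big\la\nabla W(y_1)-\nabla W(y_0),\frac{y_1-y_0}{|y_1-y_0|}\Big\ra\ge2w'\Big(\frac{|y_1-y_0|}{2}\Big).
\end{equation}
Theorem~\ref{thm:sharp} is a special case of the next result. For quadratic $w$ and bounded $\Om$, with the integrals stopped at half the diameter of $\Om$, the two bounds below are due to Gw\'o\'zd\'z \cite{g1}.

\begin{theorem}\label{thm:profile}
Let $\Om$ be open and convex, and let $w$ satisfy \eqref{eq:w}. Let $W:\Om\to\R$ be locally Lipschitz and satisfy \eqref{eq:profile} for all distinct $y_0,y_1$ outside a null subset of $\Om$. Let $T$ be the optimal transport between the probability measures $e^{-V}dx$ and $e^{-W}\mathbf 1_\Om\,dy$.
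\begin{enumerate}
\item[(i)] If $V(x)=\Lambda|x|^2/2+\mathrm{const}$, then $\|\nabla T\|_{L^\infty(\R^n)}\le\sqrt{2\Lambda/\pi}\int_0^\infty e^{-w(s)}\,ds$.
\item[(ii)] If $V$ and $\Lambda|x|^2/2-V$ are convex, then $\|\nabla T\|_{L^\infty(\R^n)}^2\le2\Lambda\int_0^\infty se^{-2w(s)}\,ds$.
\end{enumerate}
\end{theorem}

We begin with the one-dimensional models. The point that needs proof is their convexity.

\begin{lemma}\label{lem:models}
Let $w$ satisfy \eqref{eq:w}. There are convex functions $\sigma_1,\sigma_2\in C^2([0,\infty))$, vanishing at $0$, such that
\begin{align}
\frac{\sigma_1''}{\sigma_1'}+w'&=\sigma_1\sigma_1',&\sigma_1'(0)&=\bigg(\sqrt{\frac2\pi}\int_0^\infty e^{-w(s)}\,ds\bigg)^{-1},\label{eq:ode1}\\
\frac{\sigma_2''}{\sigma_2'}+w'&=s(\sigma_2')^2,&\sigma_2'(0)&=\bigg(2\int_0^\infty se^{-2w(s)}\,ds\bigg)^{-1/2}.\label{eq:ode2}
\end{align}
\end{lemma}

\begin{proof}
Define the increasing diffeomorphism $\sigma_1$ of $[0,\infty)$ by
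\[
\sqrt{\frac2\pi}\int_0^{\sigma_1(s)}e^{-x^2/2}\,dx=\frac{\int_0^se^{-w}}{\int_0^\infty e^{-w}}.
\]
Differentiation gives \eqref{eq:ode1}. We show that $\tau:=\sigma_1^{-1}$ is concave. The function $z:=\tau''/\tau'=w'(\tau)\tau'-x$ is continuous on $[0,\infty)$, is locally Lipschitz on $(0,\infty)$, and has $z(0)\le0$. Writing $w''$ for the right derivative of $w'$, we have almost everywhere
\[
z'=N-1+(z+x)z,\qquad N:=w''(\tau)(\tau')^2.
\]
Suppose that $(a,b)$ is a connected component of $\{z>0\}$, so that $z(a)=0$. On this interval $w'(\tau)>0\ge w'(0)$. By the convexity of $w'$, the function $w''(\tau)$ is then positive and nondecreasing there. As $\tau'$ is increasing on $(a,b)$, so is $N$.

If $N\le1$ throughout $(a,b)$, Gronwall's lemma and $z(a)=0$ give $z\le0$ on $(a,b)$, which is false. Otherwise $z'\ge z^2$ on some interval $(a',b)$. Then $z$ cannot return to $0$, so $b=\infty$, and $z$ blows up in finite time. This is also false. Hence $z\le0$, and $\sigma_1$ is convex.

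We turn to $\sigma_2$. By \eqref{eq:w}, the ratio $w'(s)/s$ is nondecreasing and eventually positive. Thus
\[
\zeta(s):=2e^{2w(s)}\int_s^\infty te^{-2w(t)}\,dt
\]
is finite, and $\zeta'=2w'\zeta-2s$. It follows that $\sigma_2(s):=\int_0^s\zeta^{-1/2}$ solves \eqref{eq:ode2}, and that it is convex provided $w'(s)\zeta(s)\le s$ for all $s$. This inequality is trivial if $w'(s)\le0$. If $w'(s)>0$, we use $tw'(s)\le sw'(t)$ for $t\ge s$ to get
\[
w'(s)\zeta(s)\le se^{2w(s)}\int_s^\infty2w'(t)e^{-2w(t)}\,dt=s.\qedhere
\]
\end{proof}

The comparison itself follows the scheme of \cite{g1}. We give it in full, in particular because $W$ must enter only through \eqref{eq:profile}.

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Condition \eqref{eq:profile} is preserved by mollification. By Lemma~\ref{lem:approx} and a dilation in $x$, we may assume that $(V,W,\Om)$ is regular, that \eqref{eq:profile} holds everywhere, and that $\Lambda=1$. Let $\sigma:=\sigma_1$ in case (i) and $\sigma:=\sigma_2$ in case (ii). We claim that
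\begin{equation}\label{eq:two}
\Big\la\nabla\psi(y_1)-\nabla\psi(y_0),\frac{y_1-y_0}{|y_1-y_0|}\Big\ra-2\sigma\Big(\frac{|y_1-y_0|}{2}\Big)\ge0\qquad\text{for all distinct }y_0,y_1\in\Om.
\end{equation}
Since $\sigma(s)\ge\sigma'(0)s$ and $\nabla\psi=T^{-1}$, this implies that $T$ is $1/\sigma'(0)$-Lipschitz, as required. Suppose instead that the infimum of the left-hand side of \eqref{eq:two} is $-2\ep<0$. It is finite, because the first term is positive and $\Om$ is bounded.

\smallskip
\emph{Step 1: the infimum is attained.} Take a minimizing sequence $(y_0^m,y_1^m)$ converging to $(y_0,y_1)\in\overline\Om\times\overline\Om$. As $\sigma(0)=0$, we have $y_0\ne y_1$. With $x_i^m:=\nabla\psi(y_i^m)$, the sum
\[
\la x_1^m,y_1^m-y_0^m\ra+\la x_0^m,y_0^m-y_1^m\ra
\]
is bounded. Along a subsequence, each $x_i^m$ either converges or tends to infinity with a limiting direction $e$. In the second case, Lemma~\ref{lem:infty} gives $\la e,y_i-y_{1-i}\ra>0$, and the corresponding term of the sum tends to $+\infty$. So both sequences converge, to $x_0$ and $x_1$ say, and $y_i=T(x_i)\in\Om$.

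\smallskip
\emph{Step 2: first order conditions.} Let $g(r):=2r(\sigma(r/2)-\ep)$. For distinct $z_0,z_1\in\Om$, the function
\[
Z(z_0,z_1):=\la\nabla\psi(z_1)-\nabla\psi(z_0),z_1-z_0\ra-g(|z_1-z_0|)
\]
is nonnegative, and it vanishes at $(y_0,y_1)$. Write $y_1-y_0=2su$ with $s>0$ and $|u|=1$, and set $h:=x_1-x_0$ and $M_i:=D^2\psi(y_i)$. From now on, $\sigma$ and its derivatives are evaluated at $s$, and the derivatives of $g$ at $2s$. With $\bar\sigma:=\sigma-\ep$, we have
\[
\la h,u\ra=2\bar\sigma>0,\qquad g'=2\bar\sigma+2s\sigma'>0,\qquad g''=2\sigma'+s\sigma''>0.
\]
The vanishing of $\nabla Z$ gives
\begin{equation}\label{eq:first}
M_0u=M_1u=b:=\frac{g'u-h}{2s},\qquad\text{and hence}\qquad\la b,u\ra=\sigma'.
\end{equation}

\smallskip
\emph{Step 3: second order conditions.} Put $Q(\xi_0,\xi_1):=D^3\psi(y_1)[u,\xi_1,\xi_1]-D^3\psi(y_0)[u,\xi_0,\xi_0]$. The Hessian of $Z$ is nonnegative in the direction $(\xi_0,\xi_1)$. Discarding the tangential part of the Hessian of $g(|\cdot|)$, which is nonnegative because $g'>0$, we get
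\begin{equation}\label{eq:second}
2s\,Q(\xi_0,\xi_1)\ge g''\la\xi_1-\xi_0,u\ra^2-2\la M_1\xi_1-M_0\xi_0,\xi_1-\xi_0\ra.
\end{equation}

We test \eqref{eq:second} on $n$ pairs of vectors. The first is $\xi_1^1=-\xi_0^1=u/\sqrt{\sigma'}$. By \eqref{eq:first}, the right-hand side is then $4g''/\sigma'-8$, and so $Q(\xi_0^1,\xi_1^1)\ge2\sigma''/\sigma'$.

For the others, diagonalize the two positive quadratic forms simultaneously on $b^\perp$. This gives a basis $v_2,\dots,v_n$ of $b^\perp$ and numbers $d_j>0$ with $\la M_0v_i,v_j\ra=\delta_{ij}$ and $\la M_1v_i,v_j\ra=d_j^2\delta_{ij}$. For $\xi_0^j:=v_j$ and $\xi_1^j:=v_j/d_j$,
\[
\la M_1\xi_1^j-M_0\xi_0^j,\xi_1^j-\xi_0^j\ra=(d_j-1)(d_j^{-1}-1)\le0.
\]
As $g''>0$, we get $Q(\xi_0^j,\xi_1^j)\ge0$ for $j\ge2$.

By \eqref{eq:first}, the vectors $\xi_i^1,\dots,\xi_i^n$ are orthonormal with respect to $M_i$. Thus $\sum_j\xi_i^j\otimes\xi_i^j=M_i^{-1}$ for $i=0,1$, and summing over $j$ gives
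\[
\partial_u\log\det D^2\psi(y_1)-\partial_u\log\det D^2\psi(y_0)\ge\frac{2\sigma''}{\sigma'}.
\]
We compute the left-hand side from \eqref{eq:MAdual}. Using \eqref{eq:first} and \eqref{eq:profile}, we arrive at
\begin{equation}\label{eq:key}
2\Big(\frac{\sigma''}{\sigma'}+w'(s)\Big)\le\la\nabla V(x_1)-\nabla V(x_0),b\ra.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} In case (i), the right-hand side of \eqref{eq:key} is $\la h,b\ra$. Since $|h|\ge2\bar\sigma$,
\[
\la h,b\ra=\frac{2\bar\sigma g'-|h|^2}{2s}\le2\bar\sigma\sigma'<2\sigma\sigma',
\]
which contradicts \eqref{eq:ode1}. In case (ii), $\nabla V(x_1)-\nabla V(x_0)=Ah$ for a symmetric matrix $0\le A\le\Id$. Completing the square and using $\bar\sigma<\sigma\le s\sigma'$, we find
\[
\la Ah,b\ra=\frac{g'\la Ah,u\ra-\la Ah,h\ra}{2s}\le\frac{(g')^2}{8s}=\frac{(\bar\sigma+s\sigma')^2}{2s}<2s(\sigma')^2,
\]
which contradicts \eqref{eq:ode2}. This proves \eqref{eq:two}.
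\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The potential $W+q$ satisfies \eqref{eq:profile} with $w(s)=\lambda s^2/2-Ls$, and this $w$ satisfies \eqref{eq:w}. The bounds \eqref{eq:sharp} and \eqref{eq:cvx} follow from Theorem~\ref{thm:profile}, since
\[
\sqrt{\frac{2\lambda}{\pi}}\int_0^\infty e^{-w(s)}\,ds=\int_\R e^{\ell|s|}\,d\gamma_1(s)\le2e^{\ell^2/2}
\]
and
\[
2\lambda\int_0^\infty se^{-2w(s)}\,ds=1+2\ell\int_0^\infty e^{-s^2+2\ell s}\,ds\le1+2\sqrt\pi\,\ell\,e^{\ell^2}.
\]
In the example of part (i), both measures are products of even measures on the line, so $T$ acts coordinatewise and fixes the origin. Therefore $\partial_1T_1(0)$ is the ratio of the densities of the first marginals at $0$. This ratio is $\sqrt{2\Lambda/\pi}\int_0^\infty e^{-w}$, and equality holds.
\end{proof}

\begin{remark}\label{rmk:cfj}
Let $q$ be compactly supported in $B_R$, with $D^2q\ge-\lambda_q\Id$. Along any line, the second derivative of $q$ is at least $-\lambda_q$ and vanishes outside an interval of length $2R$. So $W+q$ satisfies \eqref{eq:profile} with $w'(s)=\lambda s-\lambda_q\min\{s,R\}$, and a fortiori with $w'(s)=\lambda s-\lambda_qR$. Thus \eqref{eq:cvx} holds with $L=\lambda_qR$, and its exponential factor is $\exp(\lambda_q^2R^2/(2\lambda))$. For comparison, the constant produced in \cite{cfj} contains the factor $\exp(9\Lambda P^2)$, where $P>4\lambda_qR/\lambda$.
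\end{remark}

\section{Appendix}\label{sec:appendix}
We prove that the Dini condition in Theorem~\ref{thm:main} is necessary. The idea of letting the sections of the potential grow slowly more eccentric is familiar from the local theory; compare Wang's examples in \cite{wa}.

\begin{proposition}
Let $n\ge2$, and let $\omega$ be a modulus with $\int_0^1\omega(s)s^{-1}\,ds=\infty$. There is a function $q$ with modulus $\omega$, vanishing outside $B_1$, such that $e^{-q}\gamma_n$ is a probability measure and the optimal transport from $\gamma_n$ to $e^{-q}\gamma_n$ is not Lipschitz in any neighborhood of the origin.
\end{proposition}

\begin{proof}
Let $S_a:=\diag(e^a,e^{-a},1,\dots,1)$. Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and set
\[
u_\ep(z):=\frac12|z|^2+\frac12\chi(z)\big(|S_\ep z|^2-|z|^2\big),\qquad J_\ep:=\log\det D^2u_\ep.
\]
There are $\ep_*\in(0,1/5]$ and $C_0>0$ such that, for $0\le\ep\le\ep_*$,
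\[
\tfrac12\Id\le D^2u_\ep\le2\Id\qquad\text{and}\qquad|J_\ep|+|\nabla J_\ep|\le C_0\ep.
\]
Since $\det S_\ep=1$, the function $J_\ep$ vanishes outside $B_1\setminus B_{1/2}$.

For a small $c\in(0,\ep_*/\omega(1)]$ and $m\ge0$, define
\[
\ep_m:=c\,\omega(8^{-m}),\qquad a_m:=\sum_{i=0}^{m-1}\ep_i,\qquad A_m:=4^mS_{a_m},\qquad E_m:=A_m^{-1}(B_1).
\]
The failure of the Dini condition means that $a_m\to\infty$. Because $\ep_m\le1/5$, we have $e^{3a_m}\le2^m$, $\|A_m\|\le8^m$, and $E_{m+1}\subset\frac13E_m$. Set $\psi(0):=0$ and
\[
\psi(y):=\begin{cases}|y|^2/2&\text{if }y\notin E_0=B_1,\\16^{-m}u_{\ep_m}(A_my)&\text{if }y\in E_m\setminus E_{m+1}.\end{cases}
\]
Near $\partial E_m$, the two adjacent formulas both equal $|S_{a_m}y|^2/2$. So $\psi$ is smooth away from the origin, and
\begin{equation}\label{eq:ex}
|\nabla\psi|\le2\cdot4^{-m}e^{a_m}\quad\text{and}\quad0<D^2\psi\le2e^{2a_m}\Id\qquad\text{in }E_m\setminus E_{m+1}.
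\end{equation}
It follows that $\psi$ is $C^1$ and strictly convex on $\R^n$, and that $\nabla\psi$ is a homeomorphism of $\R^n$. Define $q:=q_1+q_2$, where
\[
q_1(y):=-\sum_{m\ge0}J_{\ep_m}(A_my)\qquad\text{and}\qquad q_2(y):=\frac{|\nabla\psi(y)|^2-|y|^2}{2}.
\]
Both functions vanish outside $B_1$, and $q_1=-\log\det D^2\psi$ away from the origin. By the change of variables formula, $\nabla\psi$ pushes $e^{-q}\gamma_n$ forward to $\gamma_n$. Hence $e^{-q}\gamma_n$ is a probability measure, and $T:=(\nabla\psi)^{-1}$ is the optimal transport from $\gamma_n$ to it. On the sets $\nabla\psi(\partial E_m)$, which shrink to the origin, $\nabla T=S_{-2a_m}$ has norm $e^{2a_m}\to\infty$.

It remains to check the modulus of $q$. Let $|y-y'|=r$. The $m$-th term of $q_1$ changes between $y$ and $y'$ by at most
\[
2C_0c\,\omega(8^{-m})\min\{1,8^mr\}\le2C_0c\,\omega(r),
\]
where we used the concavity and monotonicity of $\omega$. At each point at most one term is nonzero, so $q_1$ has modulus $4C_0c\,\omega$.

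Next, $\nabla q_2=D^2\psi\,\nabla\psi-y$ away from the origin. By \eqref{eq:ex}, $|\nabla q_2|\le5\cdot2^{-m}$ in $E_m\setminus E_{m+1}$, uniformly in $c$. For each fixed $m$, the supremum of $|\nabla q_2|$ over $E_m\setminus E_{m+1}$ tends to $0$ as $c\to0$, because $a_m$ and $\ep_m$ do. Hence the Lipschitz constant $L_c$ of $q_2$ tends to $0$ with $c$. Since $q_2$ vanishes outside $B_1$,
\[
|q_2(y)-q_2(y')|\le2L_c\min\{1,r\}\le\frac{2L_c}{\omega(1)}\,\omega(r).
\]
For $c$ small enough, $q$ therefore has modulus $\omega$.
\end{proof}

\end{document}
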